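\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\CC{\mathbb C}\def\FF{\mathbb F}
\def\Gm{\mathbb G_m}\def\Aff{\mathbb A^1}
\def\Qp{\overline{\mathbb Q}_p}\def\Ql{\overline{\mathbb Q}_{\ell}}
\def\J{\mathcal J}\def\T{\mathcal T}\def\E{\mathcal E}\def\F{\mathcal F}
\def\G{\mathcal G}\def\V{\mathcal V}\def\W{\mathcal W}
\def\p{\partial}\def\z{\zeta}\def\lan{\langle}\def\ran{\rangle}
\def\ch{\operatorname{ch}}\def\gr{\operatorname{gr}}
\def\Fr{\operatorname{Fr}}\def\fake{\operatorname{fake}}
\renewcommand{\Box}{\blacksquare}

\title[Mirrors in characteristic $p$]
{Fano manifolds have mirrors\\ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex Fano manifold has, for each odd prime $p$, a
Landau--Ginzburg mirror over a finite field of characteristic $p$, in the
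following sense. Its genus-0 Gromov--Witten invariants determine
a Frobenius operator at each point of the multiplicative group.
The eigenvalues of these operators are Weil numbers, and up to a Tate twist
they all occur in the exponential sums of a single function on a single
smooth variety. The proof reads the adelic characterization of quantum
K-theory $p$-adically, and then applies the Langlands correspondence for
function fields. For almost all $p$ we show how to return to characteristic
zero. As one application, the complex quantum connection of any Fano manifold
has a weight filtration whose graded pieces are completely reducible and
satisfy the hard Lefschetz theorem. As another, the Frobenius
eigenvalues determine the composition factors of this connection.
\end{abstract}

\maketitle

\section{Motivation}

Mirror symmetry predicts that the quantum differential equation of a Fano
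manifold $X$ comes from geometry. There should be a variety $Y$ with a
function $W$ such that the equation is solved by the oscillating integrals
$\int e^{xW}$ (see \cite{KKP}). This is known for toric manifolds and
complete intersections in them \cite{Gi}, for many flag manifolds
(e.g.\ \cite{LT}), and in other cases where $W$ can be written down.
For a general $X$ there is no candidate for $(Y,W)$. The general results
available, such as \cite{Ch,PS}, describe the singularity of the equation
at infinity and its reduction modulo $p$.

The prediction has an arithmetic side. Over a finite field the integrals
become exponential sums $\sum_y\psi(aW(y))$. By Dwork's theory, these are
traces of a Frobenius structure on the same differential equation, and by
Deligne's theorem \cite{De} the eigenvalues of Frobenius are Weil numbers.
For projective spaces one obtains Kloosterman sums, and for minuscule flag
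manifolds their generalizations \cite{HNY,LT,XZ}. Bai, Pomerleano and Seidel
\cite{BPS} conjectured that the Frobenius structure always exists. They
proved this for toric Fano manifolds, using the mirror, and deduced it for
Grassmannians. For a general $X$, their conjecture produces
certain $p$-adic numbers out of counts of rational curves. It does not say
whether these numbers are algebraic, or whether they count anything.

\medskip

In this paper we show that they do. For every Fano manifold and every odd
prime $p$, the eigenvalues are Weil numbers, and there is a pair $(Y,W)$
over a finite field whose exponential sums contain them all.

This is less than the existence of a mirror over $\CC$, which remains open.
We do not lift $Y$ to characteristic zero, we do not control its dimension,
and $Y$ sees the quantum connection only up to semisimplification.
Nevertheless, the result is strong enough to have consequences over $\CC$.

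\medskip

The source of the arithmetic is quantum K-theory. Its invariants are integers
\cite{Lee}, and their generating functions are rational in a variable $q$.
The theorem of Givental and Tonita \cite{GT} describes the poles of these
functions, which lie at the roots of unity. The way we use it can be seen in
the example of the $q$-exponential
\[ e_q(Q)=\sum_{k\geq 0}\frac{Q^k}{(1-q)(1-q^2)\cdots(1-q^k)}. \]
The leading term of the $k$th coefficient at $q=1$ is $1/k!$. This number is
$p$-adically large because of the other poles, at the roots of unity of orders
$p,p^2,\dots$, which are $p$-adically close to $1$. The nearest of them
cancel in the ratio $e_q(Q)/e_{q^{p^2}}(\kappa Q^p)$, provided that
$\kappa(q)=1$ at the primitive $p$th roots of unity. The Cauchy inequality
can then be applied on a larger disk. For a suitable $\kappa$ the leading terms
of the ratio form Dwork's series $\exp(x+x^p/p)$, and we recover
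the fact that it converges better than $e^x$. The theorem of
Givental--Tonita supplies the same cancellation for every $X$.

The idea of obtaining Frobenius structures from $q$-difference equations near
roots of unity is due to Smirnov \cite{Sm}, who worked with explicit
$q$-hypergeometric series. The limit $q\to1$ of the J-function was studied by
Milanov and Roquefeuil \cite{MR}. For the parallel story of Calabi--Yau
threefolds see \cite{BLP}.

Sections 2--4 construct the Frobenius structure. The main theorem is stated in
Section 5 and proved in Sections 6--8. The applications to the complex
quantum connection are in Section 8.

\section{The quantum connection}

Let $X$ be a smooth complex projective variety of dimension $n$ with
$c_1=c_1(T_X)$ ample. Put $H=H^{even}(X;\QQ)$; we extend scalars without
changing notation. Let $\deg$ be the operator equal to $j$ on $H^{2j}$.
We use a single Novikov variable, and count curves of degree $d$ with the
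factor $Q^{c_1(d)}$. Since $X$ is Fano, only finitely many degrees contribute to
each power of $Q$.

Let $A(Q)$ be the operator of small quantum multiplication by $c_1$. The
{\em quantum connection} of $X$ is
\[ \nabla=x\p_x+A(x). \]
Its fundamental solution is written in terms of dual bases of $H$:
\[ L(z,Q)\phi=\phi+\sum_a\phi^a\sum_{d\neq0}Q^{c_1(d)}
\lan\frac{\phi_a}{-z-\psi},\phi\ran_{0,2}^{X,d}. \]
It satisfies $(c_1-zQ\p_Q)L=LA$, and it is homogeneous:
$\lambda^{\deg}L(\lambda z,\lambda Q)\lambda^{-\deg}=L(z,Q)$. Thus
$\Pi(x):=L(-1,x)^{-1}$ has the properties
\[ \nabla\circ\Pi=\Pi\circ(x\p_x+c_1),\qquad \Pi(0)=1. \]

We give $H^{2j}$ the {\em weight} $2(n-j)$, the real dimension of the dual
cycles. This defines an increasing filtration of $H$, and hence of any
subquotient $V$ of $H$. We denote the graded pieces by $\gr_wV$. A
$c_1$-invariant subquotient is called {\em Lefschetz with center} $w$ if
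$c_1^i:\gr_{w+i}V\to\gr_{w-i}V$ is an isomorphism for every $i\geq0$.
By the hard Lefschetz theorem, $H$ itself is Lefschetz with center $n$.

\medskip

Fix an odd prime $p$ and $\pi\in\Qp$ with $\pi^{p-1}=-p$. Recall that
$|k!|\geq|\pi|^k$ and $|k!|^{1/k}\to|\pi|$. Following Dwork and \cite{BPS},
put $x=\pi t$. For a class $b\in1+H^{>0}(X;\QQ_p)$, set
\begin{equation}\label{Phi}
\Phi(t)=\Pi(\pi t)\ b\,p^{\,n-\deg}\ \Pi(\pi t^p)^{-1}.
\end{equation}
Since $c_1\Phi(0)=p\,\Phi(0)c_1$, this formal series intertwines $\nabla$ with its
pull-back under $t\mapsto t^p$. We need to choose $b$ so that $\Phi$ can be
evaluated on the circle $|t|=1$.

\section{Quantum K-theory near roots of unity}

We identify the topological K-group $K^0(X)$, modulo torsion, with a lattice in
$H$ by the Chern character. Let $\{E_a\}$ and $\{E^a\}$ be bases of this lattice
which are dual with respect to the unimodular pairing $\chi(X;E\otimes E')$.
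Let $\J(\mathbf t)$ be the big J-function of quantum K-theory \cite{GT}. Its
differential at $\mathbf t=0$ is the operator
$T(q,Q)=1+\sum_{k>0}T_k(q)Q^k$ given by
\[ TE=E+\sum_aE^a\sum_{d\neq0}Q^{c_1(d)}
\lan\frac{E_a}{1-q\mathbb L},E\ran_{0,2}^{X,d}. \]
Here $\mathbb L$ is the cotangent line bundle, and the correlators are holomorphic
Euler characteristics. For $k>0$, the matrix $T_k(q)$ is rational and vanishes
at $q=\infty$. Its Taylor coefficients at $q=0$ are {\em integer} matrices in
the basis $\{E_a\}$.

We recall three results of \cite{GT}. Near a root of unity $\z$ we always write
$q=\z e^z$, and ``module'' means a module over $\CC[[z]][[Q]]$.

\medskip

(A) \cite[Proposition 1]{GT}. Apart from $0$ and $\infty$, the poles of
$\J(\mathbf t)$ are roots of unity. Its expansion at $q=1$ is the value
$\J^{\fake}(\tilde{\mathbf t})$ of the J-function of fake quantum K-theory, where
$\tilde{\mathbf t}$ is the sum of $\mathbf t$ and the polar parts of $\J(\mathbf t)$
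at all $\z\neq1$. Fake correlators are integrals of Chern characters times the
virtual Todd class over virtual fundamental cycles.

Let $\T\subset H((z))[[Q]]$ be the tangent space to the fake cone at the
expansion of $\J(0)$. It is a module, and it is freely generated by the columns
of any matrix congruent to $1$ modulo $Q$ whose columns lie in it. The
expansion of $T$ at $q=1$ is such a matrix.

\medskip

(B) \cite[Propositions 2, 3, 8, 9]{GT}; see also \cite[Theorem 2.1]{To}.
Let $\z$ have order $m>1$, and put
\[ T^{(m)}(q,Q)=m^{\deg}\,T(q^{m^2},Q)\,m^{-\deg}. \]
Then the expansion of $\J(\mathbf t)$ at $\z$ lies in the module generated by the
columns of $\Theta_{\z}\,T^{(m)}(q,Q^m)$. Here $\Theta_{\z}$ is the
Euler--Maclaurin asymptotics of
\[ \prod_P\prod_{r\geq1}\frac{1-P^mq^{m^2r}}{1-Pq^r}, \]
and $P=e^y$ runs over the K-theoretic Chern roots of $T^*_X$.\footnote{We use the
form of the theorem in which the Adams operation $\Psi^m=m^{\deg}$ acts on
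$K^0(X)$ as well. The variable of the stem theory of \cite{GT} is our $q^m$, and
$\Psi^m$ raises it to the $m$th power again. Some references start the product at
$r=0$. This would multiply $B$ in Section 4 by a class independent of $q$, with no
effect on the argument.} Explicitly, up to a scalar series,
the logarithm of the factor corresponding to $P$ is
\begin{equation}\label{EM}
\frac1{1-e^{mz\p_y}}\ \log\frac{1-P^mq^{m^2}}{\prod_{r=1}^m(1-Pq^r)}.
\end{equation}
The fraction under the logarithm equals $1$ at $z=0$. Hence $\Theta_\z$ is an
invertible power series in $z$. Since the module does not depend on $\mathbf t$, we
may differentiate, and obtain
\begin{equation}\label{root}
T(q,Q)=\Theta_{\z}\,T^{(m)}(q,Q^m)\,G_{\z},
\end{equation}
where $G_\z$ and its inverse are power series in $z$ and $Q$.

\medskip

(C) \cite[Corollary 1 to Proposition 10]{GT}. The module $\T$ is invariant under
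$zQ\p_Q-c_1$. For $\kappa\in1+z\CC[[z]]$, multiply this operator by
$(\log\kappa)/z$ and exponentiate. We find that $\T$ is also generated by the
columns of $\kappa^{-c_1/z}\,T(e^z,\kappa Q)$.

\medskip

Give $z$ and $Q$ degree $1$, and an operator $H^{2i}\to H^{2i+2j}$ degree $j$.
Call a series in $\operatorname{End}H((z))[[Q]]$ {\em non-negative} if it has
no terms of negative degree, and call its part of degree $0$ the {\em symbol}.
The symbol of a product is the product of the symbols. The coefficient of $Q^k$ in a
non-negative series has a pole of order at most $k+n$.

\medskip

{\tt Proposition 1} (cf.\ \cite{MR}). {\em The series $T(e^z,Q)$ is non-negative,
and its symbol is $L(z,Q)$.}

\medskip

{\tt Proof.} By (B), $\J(0)$ has no poles at $\z\neq1$ modulo $Q^2$. So the input
$\tilde{\mathbf t}$ corresponding to $\mathbf t=0$ is divisible by $Q^2$.
The module $\T$ is generated by the columns of the operator
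\[ NE=E+\sum_aE^a\sum_{d,l}\frac{Q^{c_1(d)}}{l!}
\lan\frac{E_a}{1-q\mathbb L},E,\tilde{\mathbf t},\dots,\tilde{\mathbf t}
\ran_{0,l+2}^{\fake,d}. \]
Expand $1/(1-q\mathbb L)=\sum_i(\mathbb L-1)^iq^i/(1-q)^{i+1}$. The term with given
$d,l,i$ contributes only to powers $Q^k$ with $k\geq c_1(d)+2l$. The virtual
dimension is $n-1+c_1(d)+l$, so this term lowers $\deg$ by at most
$c_1(d)+l-1-i$. Its total degree is therefore at least $l$. Thus $N$ is
non-negative. Its symbol comes from $l=0$ and from the leading terms of the
Chern characters and Todd classes, and so it equals $L$.

Let $\mathfrak R$ be the ring of matrix series $\sum G_kQ^k$ in which $G_0$ does not
lower $\deg$, and $G_k$ for $k>0$ lowers it by at most $k-1$. The same count shows
that $N\in\mathfrak R$. We claim that $T\in\mathfrak R$. Assume this modulo $Q^k$.
At each root of unity we have $T=MG$ with $G$ regular, where $M=N$ or
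$M=\Theta_\z T^{(m)}(q,Q^m)$. In both cases $M\in\mathfrak R$ modulo $Q^{k+1}$, and
$M_0$ is regular and invertible. Hence $G\in\mathfrak R$ modulo $Q^k$. In
\[ T_k=M_0G_k+\sum_{i>0}M_iG_{k-i}, \]
the first term is regular, and the others lower $\deg$ by at most $k-1$. So the
components of $T_k$ which lower $\deg$ by $k$ or more have no poles. They vanish at
$q=\infty$, and are therefore zero. This proves the claim.

At $q=1$ we now have $T=NG$ with $G\in\mathfrak R$ regular and $G_0=1$. Such a $G$
is non-negative with symbol $1$. $\Box$

\medskip

Let $C_m(q)$ be the $m$th cyclotomic polynomial, and put
\[ D_k(q)=\prod_{m\leq k}C_m(q)^{\lfloor k/m\rfloor+n}. \]

{\tt Proposition 2.} {\em The coefficients of $Q^k$ in $T$ and $T^{-1}$,
multiplied by $D_k(q)$, are matrices over $\ZZ[q]$ in the basis $\{E_a\}$.
The series $\Pi(\pi t)$ and $\Pi(\pi t)^{-1}$ converge for $|t|<1$.}

\medskip

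{\tt Proof.} Both $T$ and $T^{-1}$ are non-negative at $q=1$, so the pole there
has order at most $k+n$. By (\ref{root}), the pole at a root of unity of order $m$
has order at most $\lfloor k/m\rfloor+n$, and is absent if $m>k$. The products
with $D_k$ are thus polynomials. Their Taylor coefficients at $q=0$ are integers.

We have $C_m(1)=p$ if $m>1$ is a power of $p$, and $|C_m(1)|=1$ for all other $m>1$.
So the value of $D_k/(q-1)^{k+n}$ at $q=1$ has absolute value at least
$k^{-n}|\pi|^k$. Passing to symbols, we see that the coefficients of $x^k$ in
$\Pi(x)^{\pm1}$ are $O(k^n|\pi|^{-k})$. $\Box$

\section{From $q=\z$ to $q=1$}

{\tt Proposition 3.} {\em There is a characteristic class $b$ of $T_X$ such that
the series (\ref{Phi}) and its inverse converge on a disk of radius greater
than $1$.}

\medskip

{\tt Proof.} Choose $\rho\in p^{\QQ}$ with $|\pi|<\rho<|\pi|^{2/p}$, and consider
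the $p$-adic disk $|q-1|\leq\rho$. The only roots of unity in it are $1$ and the
primitive $p$th roots $\z$. Let $\|\cdot\|$ be the Gauss norm of the disk. It is
multiplicative on meromorphic functions, and bounds the values of holomorphic
ones. We have
\[ \|C_1\|=\rho,\qquad\|C_p\|=\rho^{p-1},\qquad\|C_{p^j}\|=|p|\quad(j\geq2), \]
and $\|C_m\|=1$ for all other $m$. Since $\|q^p-1\|=\rho^p<|\pi|$, the function
$h=\log q^p$ is $q^p-1$ times a unit, and $\|h\|=\rho^p$. Near $1$ and near
each $\z$ we have $h=pz$. Put
\[ \kappa(q)=1-\frac{C_p(q)}{(q-1)^{p-1}}=-\frac{p\,u(q)}{(q-1)^{p-1}},
\qquad u\in1+(q-1)\ZZ[q]. \]
Then $\kappa(\z)=1$ and $\|\kappa\|=|p|\rho^{1-p}$.

\medskip

{\em Step 1. The germs $\Theta_\z\kappa^{-c_1/h}$ come from one function on the
disk.} With $P=e^y$, let
\[ f=\frac{1-P^pq^{p^2}}{\kappa\prod_{r=1}^p(1-Pq^r)}
=\frac{C_p(Pq^p)}{\kappa\prod_{r=1}^{p-1}(1-Pq^r)},\qquad
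f_j=\p_y^j\log f\,\big|_{y=0}. \]
At $q=\z$ we have $f=1$ identically in $y$. The function $f|_{y=0}$ has no zeros or
poles on the disk, and it equals $1$ at $\z$. Its distance from $1$ is therefore less
than $1$, and $f_0$ is holomorphic.

For $j>0$, the $j$th derivative of $\log(1-aP)$ at $y=0$ is an integer polynomial
of degree $j$ in $1/(1-a)$. In our case either $a=q^r$ with $0<r<p$, and then
$\|1-a\|=\rho$, or $a=\xi q^p$ with $\xi$ a primitive $p$th root of unity, and then
$|1-a|=|\pi|$ on the whole disk. Hence $\|f_j\|\leq|\pi|^{-j}$, and $f_j$ has a single
pole, of order at most $j$, at $q=1$. All $f_j$ with $j\geq0$ vanish at each $\z$.
Using the Bernoulli numbers $\mathsf B_i$, define
\[ \beta_j=-\sum_{i\geq0}\frac{\mathsf B_i}{i!}\,h^{i-1}f_{i+j-1},\qquad
B(q)=\exp\sum_{j=1}^n\beta_j(q)\ch_j(T_X^*). \]
Each term of $\beta_j$ becomes holomorphic on the disk after multiplication by
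$(q-1)^j$. Since $|\mathsf B_i|\leq p$, the $i$th term has norm
$O\big((\rho^p/|\pi|^2)^i\big)$, which tends to $0$. So $B$ is meromorphic on the
disk, with a pole only at $q=1$, where it is non-negative.

Near $\z$, the $i$th term is divisible by $z^i$, and $\sum_{j>0}\beta_jy^j/j!$ is
the series $(1-e^{h\p_y})^{-1}\log f$ without its constant term. The operator
$(1-e^{h\p_y})^{-1}$ takes $-\log\kappa$ to $(y/h)\log\kappa$ plus a constant.
Comparing with (\ref{EM}), we find that the germ of $B$ at $\z$ is
$\Theta_\z\kappa^{-c_1/h}$, up to an invertible scalar series.

\medskip

{\em Step 2. Cancellation of poles.} Put
\[ F=\sum_kF_k(q)Q^k=T(q,Q)^{-1}\ B(q)\ T^{(p)}(q,\kappa Q^p). \]
Apply (C) with $p^2z$ in place of $z$, and conjugate by $p^{\deg}$. We see that near $\z$
the columns of $T^{(p)}(q,Q^p)$ and of $\kappa^{-c_1/h}T^{(p)}(q,\kappa Q^p)$ generate
the same module. By (\ref{root}) and Step 1, $F$ is regular at each $\z$. (These are
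statements about formal series over $\QQ(\z)$, so they hold $p$-adically.) Thus the only
pole of $F_k$ on the disk is at $q=1$.

At $q=1$ all three factors of $F$ are non-negative, because $\kappa Q^p$ is
$-pz^{1-p}Q^p$ plus terms of degree greater than $1$. By homogeneity, the symbol of the
third factor is
\[ p^{\deg}L(p^2z,-pz^{1-p}Q^p)\,p^{-\deg}=p^{-\deg}L(z,-z^{1-p}Q^p/p)\,p^{\deg}. \]
Let $b$ be the value at $z=-1$ of the symbol of $B$. Since $-(\pi t)^p/p=\pi t^p$, the
symbol of $F$ at $z=-1$, $Q=\pi t$ is $\Phi(t)\,p^{\deg-n}$.

\medskip

{\em Step 3. The Cauchy inequality.} Put $R=\rho^{2-1/p}|\pi|^{1/p}$. Multiplying the
norms of the cyclotomic factors, we find that for some $C>0$
\[ \|D_k(q)\|\geq Ck^{-n}R^k,\qquad
\|D_k(q^{p^2})\|\geq Ck^{-n}\big(|p|\rho^p|\pi|\big)^k. \]
For the second bound, note that $\|q^{p^2}-1\|=|p|\rho^p$, and
$\|C_{p^j}(q^{p^2})\|=|p|$ for all $j\geq1$. Now $|p|\rho^p|\pi|=\|\kappa\|R^p$. By
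Proposition 2, the coefficient of $Q^k$ in each outer factor of $F$ has norm
$O(k^nR^{-k})$. Hence $\|F_k\|=O(k^{2n}R^{-k})$.

A matrix entry of $F_k$ which raises $\deg$ by $j$ becomes holomorphic on the disk after
multiplication by $(q-1)^{k+j}$. The value of the product at $q=1$ is the corresponding
coefficient of the symbol. So the coefficient of $t^k$ in $\Phi$ is
$O\big(k^{2n}(|\pi|\rho/R)^k\big)$, and the radius of convergence of $\Phi$ is at least
\[ \frac{R}{|\pi|\rho}=\left(\frac{\rho}{|\pi|}\right)^{1-1/p}>1. \]
Finally, $\det\Phi$ is a non-zero solution of a first order linear equation without
singular points in $\Aff$. Hence it has no zeros in the disk of convergence. $\Box$

\medskip

{\tt Remark.} Put $y=sz$ and let $z\to0$ near $q=1$. Then $f$ tends to
$-1/((s+1)\cdots(s+p-1))$, which is $\Gamma_p(s)/\Gamma_p(s+p)$ for Morita's function
$\Gamma_p$. This agrees with the constant term $\Gamma_p(T_X)$ predicted in \cite{BPS},
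and $B$ is a relative of Koblitz's $q$-extension \cite{Ko} of $\Gamma_p$. Below we use
only that $b\in1+H^{>0}$.

\section{Mirrors over finite fields}

For a finite field $k$ with $p^e$ elements and $a\in k^{\times}$, let $\hat a$ be the
Teichm\"uller lift of $a$. By Proposition 3 we can define the {\em quantum Frobenius
operator}
\[ \Fr_a=\Phi(\hat a)\,\Phi(\hat a^p)\cdots\Phi(\hat a^{p^{e-1}}):\ H\to H. \]
It depends only on the genus-0 GW-invariants and the Chern classes of $X$.

A {\em Weil number of weight} $w\in\ZZ$, relative to $k$, is an algebraic number which is
integral over $\ZZ[1/p]$ and all of whose complex conjugates have absolute value
$|k|^{w/2}$. Weil numbers form a group.

Fix a prime $\ell\neq p$, an isomorphism $\Qp\cong\Ql$, and a non-trivial additive
character $\psi$ of $\FF_p$. Given a function $W:Y\to\Aff$ over $k$, let $\E_W$ be
the $\ell$-adic sheaf on $\Gm$ with the stalks
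\[ (\E_W)_a=\bigoplus_iH^i_c\big(Y_{\bar k},\mathcal L_\psi(aW)\big), \]
where $\mathcal L_\psi$ is the Artin--Schreier sheaf. The super-trace of Frobenius on
this stalk is the exponential sum $\sum_y\psi(\operatorname{Tr}aW(y))$.

\medskip

{\tt Theorem.} {\em Let $X$ be a Fano manifold of dimension $n$, and $p$ an odd prime.

{\em (i)} The eigenvalues of all the operators $\Fr_a$ are Weil numbers. Their weights lie
between $0$ and $2n$, and do not depend on $a$. There is a semisimple lisse $\ell$-adic
sheaf $\F_X$ on $\Gm$ over $\FF_p$ whose Frobenius at each point $a$ has the same
characteristic polynomial as $\Fr_a$.

{\em (ii)} There are a finite field $k$ of characteristic $p$, a smooth variety $Y$ over $k$,
a projective morphism $W:Y\to\Aff$, and an integer $s$, such that the Tate twist
$\F_X(-s)$ is, over $k$, a subquotient of $\E_W$.

{\em (iii)} For all but finitely many $p$, the weights in {\em (i)} are all equal to $n$
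if and only if the quantum connection of $X$ is completely reducible over $\CC(x)$.}

\medskip

{\tt Remarks.} (1) The variety $Y$ may be disconnected. Part (ii) says in particular that
for every finite extension $k'$ of $k$ and every non-zero $a\in k'$, the eigenvalues of
$|k'|^s\Fr_a$ are Frobenius eigenvalues of the exponential sum of $aW$. The same pair
$(Y,W)$ serves for all $a$.

(2) The condition in (iii) holds whenever $U=A(1)$ has distinct eigenvalues. Indeed, the
gauge transformation $x^{\deg}$ turns $\nabla$ into
\begin{equation}\label{Birk}
x\p_x-\deg+\,xU.
\end{equation}
For the Poincar\'e pairing, $U$ is self-adjoint and $\deg-n/2$ is skew. So if $S(x)$ is a
subconnection, then so is $S(-x)^{\perp}$. The limit at $x=\infty$ of their intersection is
an isotropic $U$-invariant subspace, hence zero, and the two are complementary. In this
case we obtain, for almost all $p$, the estimate
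\[ |\operatorname{tr}\Fr_a|\leq\dim H\cdot|k|^{n/2} \]
in every complex embedding. For projective spaces, this is Deligne's bound on
Kloosterman sums.

\section{Weights}

Consider $\nabla$ over the ring of functions analytic on some annulus
$1-\epsilon<|t|<1+\epsilon$, with coefficients in a finite extension of $\QQ_p$. By
Proposition 3, the pair $(\nabla,\Phi)$ is an overconvergent $F$-isocrystal on $\Gm$ over
$\FF_p$. We denote it by $\V_X$. By a {\em subisocrystal} we mean a $\nabla$-invariant
submodule, not necessarily preserved by $\Phi$.

We need the following facts about overconvergent $F$-isocrystals with coefficients in
$\Qp$ on a smooth curve over a finite field.

\medskip

(F1) An object of rank one is a constant twist of an object of finite order
\cite[Lemma 1.1.3]{Ke2}.

(F2) An irreducible object with determinant of finite order has an $\ell$-adic companion,
i.e.\ a lisse sheaf with the same characteristic polynomials of Frobenius
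\cite[Theorem 4.2.2]{Abe}, \cite[Th\'eor\`eme VI.9]{La}. The eigenvalues are Weil numbers
of weight $0$ \cite[Th\'eor\`eme VII.6]{La}.

(F3) Suppose that an object is pure of weight $w$ and unipotent at a boundary point. Then the
$i$th graded piece of the monodromy filtration at this point is pure of weight $w+i$
\cite[Theorem 10.8]{Cr2}.

(F4) An object with pure composition factors has an increasing filtration by weights. A
pure object is completely reducible as an isocrystal without Frobenius
\cite[Section 4.3]{AC}.

(F5) The characteristic polynomials of Frobenius determine the composition factors
\cite[Appendix]{Abe}.

\medskip

By Proposition 2, $\Pi$ identifies $\nabla$ with $t\p_t+c_1$ on the disk $|t|<1$. On an
annulus, every subconnection of $t\p_t+c_1$ is spanned by constant vectors. Indeed, its
determinant is a rank one subconnection of a unipotent connection. It is thus spanned by a
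horizontal section, and horizontal sections are constant since the residue is nilpotent.
Consequently, for $1-\epsilon<|t|<1$ a subisocrystal $\V\subset\V_X$ is spanned by $\Pi V$,
for a unique $c_1$-invariant subspace $V\subset H$. We call $V$ the {\em limit} of $\V$,
and use the same word for subquotients. If $\V$ is preserved by $\Phi$, then $V$ is
preserved by $\Phi(0)$.

\medskip

{\tt Proposition 4.} {\em Each quotient in a composition series of the $F$-isocrystal
$\V_X$ is pure of some integer weight $w$ with $0\leq w\leq2n$. Its Frobenius eigenvalues
are Weil numbers, and it has an $\ell$-adic companion. The limit of any subquotient
$F$-isocrystal which is pure of weight $w$ is Lefschetz with center $w$.}

\medskip

{\tt Proof.} Let $\V$ be such a quotient, of rank $r$ and with limit $V$. The operator
$\Phi(0)=b\,p^{n-\deg}$ preserves the filtration of $H$, and acts on $\gr_iV$ by $p^{i/2}$.
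Let
\[ w=\frac1r\sum_ii\dim\gr_iV \]
be the mean weight of $V$. Clearly $0\leq w\leq2n$.

Glue $\V$ to $\Pi V$ along the annulus. Since $c_1$ has trace zero on $V$, this extends
$\det\V$ to an $F$-isocrystal on $\Aff$, whose Frobenius at the origin is $p^{rw/2}$. By
(F1), the twist of $\V$ by $p^{-w/2}$ has determinant of finite order. By (F2), $\V$ is pure
of weight $w$ and has a companion.

Now let $\V$ be any pure subquotient of weight $w$. By (F3), the monodromy filtration of
$c_1$ on $V$, shifted by $w$, is the filtration by the absolute values of the eigenvalues of
$\Phi(0)$. The latter is the filtration induced from $H$. Hence $w$ is an integer, and $V$
is Lefschetz with center $w$. For the composition factors, (F2) now shows that the
eigenvalues are Weil numbers of weight $w$. $\Box$

\medskip

Let $\F_X$ be the direct sum of the semisimplified companions. This proves part (i) of the
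theorem.

\section{Constructing the potential}

We use the geometric content of Lafforgue's theorem.

\medskip

(G) Let $\G$ be a geometrically irreducible lisse sheaf on a curve over a finite field $k$.
Then, over $\bar k$ and on a dense open set, $\G$ is a subquotient of $R^if_!\Ql$ for some
separated morphism $f$ of finite type \cite[Chapitre VI]{La}.

\medskip

In more detail, after a constant twist $\G$ has determinant of finite order. Lafforgue finds
a Tate twist of $\G\boxtimes\G^{\vee}$ in the compactly supported cohomology of a stack of
shtukas of finite type over the square of the curve. To obtain (G), one fixes a general value
of the second coordinate, and stratifies this Deligne--Mumford stack by gerbes over schemes.

\medskip

{\tt Lemma.} {\em Let $f:Z\to\Aff$ be separated and of finite type over $\bar k$. Each simple
constituent of the perverse cohomology of $Rf_!\Ql$ occurs in the perverse cohomology of
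$RW_*\Ql$ for some smooth $Y$ and some projective $W:Y\to\Aff$.}

\medskip

{\tt Proof.} We use induction on $\dim Z$. By excision, we may replace $Z$ with a dense open
subset, and so assume that it is affine and integral. Embed $Z$ as a dense open set in a
variety $\bar Z$ projective over $\Aff$. By \cite{dJ}, there is a projective, generically
\'etale alteration $Y\to\bar Z$ with $Y$ smooth. After shrinking $Z$, its preimage $Y^\circ$
is a finite \'etale cover. The direct image from $Z$ is then a direct summand of the one from
$Y^\circ$. It remains to apply excision and the induction hypothesis to
$Y\setminus Y^\circ$. $\Box$

\medskip

{\tt Proof of part (ii).} Over a sufficiently large $k$, the sheaf $\F_X$ is a direct sum of
geometrically irreducible sheaves. We will treat one summand $\F$, for all sufficiently large
$k$ and $s$. The disjoint union of the resulting varieties then serves for $\F_X$.

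The Fourier--Deligne transform $\mathrm{FT}$ is an exact self-equivalence of the category of
perverse sheaves on $\Aff$ \cite{Lau}. Write the intermediate extension of $\F[1]$ to $\Aff$ as
$\mathrm{FT}(\mathcal P)$. Then $\mathcal P$ is geometrically simple. So it is either supported
at a point, or is the intermediate extension of $\G[1]$ for some $\G$ as in (G). In the first
case take $Y$ to be the point. In the second, apply (G) and the lemma. In either case, after
enlarging $k$ we have a smooth $Y$ and a projective $W$ over $k$ such that
$\mathcal P_{\bar k}$ is a constituent of some $\mathcal Q={}^pH^i(RW_*\Ql)$ over $\bar k$.

By \cite{BBD}, $\mathcal Q$ is geometrically semisimple. Hence
$\operatorname{Hom}(\mathcal P_{\bar k},\mathcal Q_{\bar k})\neq0$. An eigenvector of Frobenius
in this space embeds a constant twist $\mathcal P^{(\gamma)}$ into $\mathcal Q$ over $k$. Here
the twist multiplies Frobenius at $k$-points by $\gamma\in\Ql^{\times}$.

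Apply $\mathrm{FT}$. A perverse sheaf on a curve has cohomology sheaves only in degrees $-1$
and $0$. Therefore $\mathcal H^{-1}$ preserves embeddings, and
$\mathcal H^{-1}(\mathrm{FT}(\mathcal Q))$ is a subquotient of
$\mathcal H^{i-1}(\mathrm{FT}(RW_*\Ql))$. By proper base change, the sum of the cohomology
sheaves of $\mathrm{FT}(RW_*\Ql)$ restricts on $\Gm$ to $\E_W$. Thus $\F^{(\gamma)}$ is a
subquotient of $\E_W$.

It remains to remove $\gamma$. The stalk $(\E_W)_1$ is a summand in the compactly supported
cohomology of an Artin--Schreier cover of $Y$, so its Frobenius eigenvalues are Weil numbers
\cite{De}. By part (i), so are those of $\F_1$. Hence $\gamma$ is a Weil number. For every
large $s$, the number $|k|^s/\gamma$ is then an algebraic integer of some weight $m>0$. An
$m$th root of it is an algebraic integer of weight $1$. By Honda's theorem \cite{Ho}, this root
is a Frobenius eigenvalue on $H^1$ of an abelian variety $J$ over $k$. So $|k|^s/\gamma$ is an
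eigenvalue on $H^m(J^m)$. Replace $Y$ with $Y\times J^m$, and $W$ with its pull-back. By the
K\"unneth formula, $\F(-s)$ is a subquotient of the new $\E_W$. $\Box$

\section{Back to characteristic zero}

In principle, $\V_X$ could have subisocrystals which are invisible over $\CC(x)$. We now show
that for almost all $p$ it has none. Comparisons of this kind go back to Baldassarri \cite{Ba};
in our situation there is a direct argument.

Let $M$ be a diagonal integer matrix and $U$ a matrix over $\overline\QQ$, both of size $r$. The
coefficients of a horizontal section $\sum y_dx^d$ of the connection $x\p_x+M+xU$ satisfy
\begin{equation}\label{rec}
(d+M)\,y_d=-U\,y_{d-1}.
\end{equation}
For a solution of (\ref{rec}) defined for large $d$, we call $\limsup|y_d|^{1/d}$ its
$p$-adic {\em growth}.

\medskip

{\tt Lemma.} {\em There is a non-zero algebraic number $c(M,U)$, equal to $\pm\det U$ if $U$ is
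invertible, with the following property. Embed $\overline\QQ$ into $\Qp$. Suppose that $c(M,U)$
is a unit, and that all solutions of (\ref{rec}) have growth at most $|\pi|^{-1}$. Then any
solution of growth less than $|\pi|^{-1}$ vanishes for large $d$.}

\medskip

{\tt Proof.} Put $K(d)=-(d+M)^{-1}U$. Over the field $\overline\QQ(d)$, the images of the
products $K(d)K(d-1)\cdots K(d-i)$ decrease with $i$, and stabilize at a subspace $I(d)$ of some
dimension $m$. We have $K(d)I(d-1)=I(d)$. For large integers $d$, every solution lies in $I(d)$,
and $K(d):I(d-1)\to I(d)$ is an isomorphism. So the germs of solutions at $d=\infty$ form a
space of dimension $m$. If $m=0$, there is nothing to prove.

Let $v(d)$ be a Pl\"ucker vector of $I(d)$ whose entries are coprime polynomials. The matrix
$\det(d+M)\cdot\bigwedge^mK(d)$ is polynomial. Hence
\[ {\textstyle\bigwedge^m}K(d)\,v(d-1)=\frac{g(d)}{\det(d+M)}\,v(d) \]
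for a non-zero {\em polynomial} $g$. Since $K(d)=O(1/d)$ at infinity, the degree of $g$ is at
most $r-m$. Let $c(M,U)$ be the leading coefficient of $g$.

Let $\alpha$ be an algebraic number, and let $j$ run over $d_0\leq j\leq d$, where $d_0$ is
large and fixed. Suppose that $|j-\alpha|$ is minimal at $j=j_0$. Then
$|j-\alpha|\geq|j-j_0|$ for all $j$, while $|j_0-\alpha|\geq d^{-C}$ by Liouville's inequality.
Therefore $\prod_j|j-\alpha|\geq d^{-C}|\pi|^d$. If $\alpha$ is an integer, then the $d$th root
of the product tends to $|\pi|$. Finally, $|v(d)|$ is bounded below, by coprimality. For a basis
$y^1,\dots,y^m$ of germs of solutions we conclude that
\[ \liminf\,|y^1_d\wedge\dots\wedge y^m_d|^{1/d}\geq|\pi|^{\deg g-r}\geq|\pi|^{-m}. \]
This is impossible if one of the $y^i$ has growth less than $|\pi|^{-1}$. $\Box$

\medskip

{\tt Proposition 5.} {\em Let $\nabla$ be a finite direct sum of quantum connections of Fano
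manifolds. For all but finitely many $p$, every subisocrystal of $\nabla$ comes from a
subconnection defined over $\Qp(x)$.}

\medskip

{\tt Proof.} By (\ref{Birk}), the exterior powers of $\nabla$ have the form $x\p_x+M_r+xU_r$.
We exclude the primes dividing the denominators of the matrices $U_r$. We also exclude those
above which one of the finitely many numbers $c(M_r,U_r-a)$, with $a$ an eigenvalue of $U_r$,
fails to be a unit.

Let $\V$ be a subisocrystal of rank $r$ with limit $V$. We first determine $\det\V$. The
Frobenius pull-back permutes the composition factors of the isocrystal $\nabla$, so some power
of it fixes $\det\V$. By (F1) and \cite{Cr1}, $\det\V$ corresponds to a character of finite
order of the geometric fundamental group of $\Gm$. The character is unramified at $0$, since
$\det\V$ is trivial on the inner annulus.

By \cite{Ts}, its Swan conductor at $\infty$ is the $p$-adic irregularity of $\det\V$. To bound
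the latter, let $R(\sigma)$ be the generic radius of convergence of $\bigwedge^r\nabla$ on the
circle $|t|=\sigma$. The function $\log(\sigma/R(\sigma))$ is convex in $\log\sigma$
\cite[Theorem 11.3.2]{Ke1}. It vanishes at $\sigma=1$, because of the Frobenius structure. For
large $\sigma$, the matrix of the system $\p_t+M_r/t+\pi U_r$ has norm at most $|\pi|$, so
$R(\sigma)\geq1$. By convexity, $R(\sigma)\geq1$ for all $\sigma\geq1$. Hence the Swan conductor
is at most $1$, and the character is an Artin--Schreier character of a linear function.

In other words, $\det\V$ is Dwork's isocrystal with the horizontal section $e^{-a\pi t}$, for
some $a$ with $|a|\leq1$. Only the residue class of $a$ matters. If this class contains an
eigenvalue of $U_r$, we take $a$ to be this eigenvalue. Otherwise we take any algebraic number
in the class, and then $\det(U_r-a)$ is a unit. In both cases $c(M_r,U_r-a)$ is a unit.

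Let $y(x)$ be the Pl\"ucker vector of $x^{\deg}\Pi(x)V$, computed from a constant basis of $V$.
Then $e^{ax}y(x)$ is horizontal for $x\p_x+M_r+x(U_r-a)$. It is also a constant multiple of a
generator of $\det\V$, so its radius of convergence in $x$ is greater than $|\pi|$. Its
coefficients thus have growth less than $|\pi|^{-1}$.

Any solution of the same recursion has growth at most $|\pi|^{-1}$. Indeed, its generating
series solves the differential equation with a polynomial right hand side. By Proposition 2,
the equation is equivalent on the punctured disk $|x|<|\pi|$ to $x\p_x$ plus a constant
nilpotent matrix. Inverting such an operator does not decrease the radius of convergence.

By the lemma, $e^{ax}y(x)$ is a polynomial. So the Pl\"ucker coordinates of $\V$ are rational
functions. $\Box$

\medskip

We now identify $\Qp$ with $\CC$. The limit of a subconnection over $\CC(x)$ is simply its
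limit at $x=0$ in the Grassmannian of $H$.

\medskip

{\tt Corollary 1.} {\em The quantum connection of a Fano manifold of dimension $n$ has a
filtration $0=\W_{-1}\subset\W_0\subset\dots\subset\W_{2n}$ by subconnections over $\CC(x)$
such that each $\W_w/\W_{w-1}$ is completely reducible, and its limit is Lefschetz with
center $w$.}

\medskip

{\tt Proof.} Choose $p$ as in Proposition 5, and take the weight filtration of $\V_X$ given by
Proposition 4 and (F4). By Proposition 5, it is defined over $\CC(x)$. A subconnection of
$\W_w/\W_{w-1}$ has a complementary subisocrystal by (F4), and this complement is defined over
$\CC(x)$ as well. The Lefschetz property was proved in Proposition 4. $\Box$

\medskip

{\tt Proof of part (iii).} Let $p$ be as in Proposition 5. If all weights are equal to $n$, the
filtration has a single step, and the connection is completely reducible.

Conversely, suppose that the connection is completely reducible. Let $\W_w$ be the lowest
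non-zero step. It has a complement, so its limit $V$ is a direct summand of $H$ as a module
over $c_1$. By the classical hard Lefschetz theorem, the filtration of $H$ is the monodromy
filtration of $c_1$ centered at $n$. It therefore induces on $V$ the monodromy filtration
centered at $n$. Hence $w=n$. The mean of all the weights is also $n$, so no higher weights
occur. $\Box$

\medskip

This completes the proof of the theorem. Our last corollary shows that the passage to a finite
field loses nothing except extensions.

\medskip

{\tt Corollary 2.} {\em Let $X$ and $X'$ be Fano manifolds. There is a finite set of primes
such that, if $\F_X\cong\F_{X'}$ for a single prime $p$ outside this set, then the quantum
connections of $X$ and $X'$ have the same composition factors over $\CC(x)$.}

\medskip

{\tt Proof.} By (F5), the composition factors of $\V_X$ and $\V_{X'}$ are pairwise isomorphic.
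The graph of each isomorphism is a subquotient of $\V_X\oplus\V_{X'}$. By Proposition 5, these
factors and these graphs are defined over $\CC(x)$. $\Box$

\end{document}
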